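\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}\newcommand{\PP}{\mathbb P}\newcommand{\BB}{\mathbb B}
\newcommand{\BA}{\mathrm{BA}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}\newcommand{\cW}{\mathcal W}\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\bv}{\mathbf v}\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}
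\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Invariant measures and badly approximable points]{Invariant measures on self-affine sets and badly approximable points: a Host-type theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an ergodic invariant measure of an affine iterated function system on $\R^d$. Suppose that $\mu$ has dimension greater than $d-1$, or more generally that its conditional measures are not carried by quadrics. We prove that, for any choice of weights, the diagonal trajectory of $\mu$-almost every point equidistributes in the space of lattices. In particular the badly approximable points are $\mu$-null. No independence, mixing, separation, conformality or rationality is assumed. For $d=1$ it follows that almost every point, for any ergodic $\times p$-invariant measure of positive entropy, has a continued fraction expansion with the Gauss frequencies.
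\end{abstract}
\maketitle

Let $d\in\N$. A point $x\in\R^d$ is \emph{badly approximable} if
\[
\inf_{q\in\N}q^{1/d}\dist(qx,\Z^d)>0 .
\]
The set $\BA_d$ of these points has Hausdorff dimension $d$ and Lebesgue measure zero \cite{Schmidt}. One would like both facts to persist on a fractal defined by a dynamical system, with the invariant measures of the system in place of Lebesgue measure.

Das, Fishman, Simmons and Urba\'nski \cite{DFSU} were the first to carry the dimension statement beyond conformal systems. For a large class of self-affine sponges, they showed that the dimension of the badly approximable points in the sponge is at least the supremum of the dimensions of all invariant measures. This paper concerns the measure statement, for the same supply of measures. We show that an invariant measure cannot see $\BA_d$ unless it is degenerate, and that its typical points have the same trajectory statistics as Lebesgue typical points.

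Earlier work is of two kinds. The first uses random walks. Simmons and Weiss \cite{SW} proved equidistribution of typical trajectories for self-similar measures. Prohaska and Sert \cite{PS} treated Markov measures and left general Gibbs measures open. Prohaska, Sert and Shi \cite{PSS} treated certain self-affine measures, with weights dictated by the contraction ratios, and Khalil, Luethi and Weiss \cite{KhLW} proved nullity for all weights on rational self-similar carpets. Effective results are due to B\'enard, He and Zhang \cite{BHZ} for self-similar measures, and to Aggarwal and Gorodnik \cite{AG} and Zhang \cite{Zhang} for products of such measures. In all of these results the digits are independent or Markov.

The second kind allows general invariant measures but needs arithmetic. Using the measure rigidity theorem of Lindenstrauss \cite{Lin}, Einsiedler, Fishman and Shapira \cite{EFS} proved that, for an ergodic $\times p$-invariant measure of positive entropy, almost every continued fraction expansion contains every finite pattern. They also obtained results on the two-torus; see also Shi \cite{Shi}. These arguments average over the measure, and they do not give the frequencies of the patterns at individual points. The pointwise statement would be the continued fraction analogue of Host's theorem \cite{Host} on normality in an independent base. Hochman and Shmerkin \cite{HS} proved results in the opposite direction, from Gauss-invariant measures to normality in integer bases. To our knowledge the analogue itself has remained open. It is a special case of our theorem.

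A general invariant measure presents two difficulties. Its digits cannot be resampled, so there is no random walk. It may also be almost deterministic over long ranges of scales, so that nearby trajectories separate at scales where the measure does not branch. We explain how both are handled after stating the results.

\section{Main results}

\begin{definition}
An \emph{affine IFS} is a finite family $\Phi=(\phi_i)_{i\in E}$ of invertible maps $\phi_i(x)=A_ix+v_i$ of $\R^d$ that are contractions for some norm. For a word $w$, let $\phi_w$ be the corresponding composition and $A_w$ its linear part. Let $\sigma$ be the shift on $\Sigma=E^\Z$. For $\omega\in\Sigma$ write $\omega^-=(\omega_n)_{n\le0}$, $\omega^+=(\omega_n)_{n\ge1}$ and $\omega|n=\omega_1\cdots\omega_n$. The \emph{coding map} $\pi(\omega)=\lim_n\phi_{\omega|n}(0)$ depends only on $\omega^+$.
\end{definition}

\begin{definition}
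Let $\PP$ be an ergodic $\sigma$-invariant probability measure on $\Sigma$, and let $\PP_\omega$ be the conditional law of $\omega^+$ given $\omega^-$. We call $\PP$ \emph{nondegenerate} if, for almost every $\omega$, no nonzero polynomial of degree at most $2$ vanishes $\pi_*\PP_\omega$-almost everywhere.
\end{definition}

\begin{example}\label{ex}
(a) By Feng \cite[\S1.2]{Feng}, $\pi_*\PP$ and almost all of the measures $\pi_*\PP_\omega$ are exact dimensional, with the same dimension. So $\PP$ is nondegenerate whenever $\dim\pi_*\PP>d-1$.

(b) If $\PP$ is the Gibbs measure of a H\"older potential on $\Sigma$, then $\PP_\omega$ has full support. So $\PP$ is nondegenerate, whatever its dimension, unless the limit set lies in a quadric.
\end{example}

Let $G=\SL_{d+1}(\R)$, let $X$ be the space of unimodular lattices in $\R^{d+1}$, and let $m_X$ be its $G$-invariant probability measure. A \emph{weight} is a vector $\mathbf r=(r_1,\dots,r_d)$ of positive numbers with sum $1$. Put
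\[
a_t=\diag(e^{r_1t},\dots,e^{r_dt},e^{-t}),\qquad u(x)=\begin{pmatrix}I&x\\0&1\end{pmatrix}.
\]

\begin{definition}
A point $x\in\R^d$ is of \emph{$\mathbf r$-generic type} if for every $f\in C_c(X)$,
\[
\frac1T\int_0^Tf(a_tu(x)\Z^{d+1})\,dt\longrightarrow\int f\,dm_X .
\]
\end{definition}

\begin{theorem}\label{main}
Let $\Phi$ be an affine IFS on $\R^d$, let $\PP$ be a nondegenerate ergodic measure, and let $\mathbf r$ be a weight. Then $\pi_*\PP$-almost every point is of $\mathbf r$-generic type.
\end{theorem}

A point is badly approximable with weight $\mathbf r$ exactly when its trajectory is bounded \cite{Dani,Kl}. Hence:

\begin{corollary}\label{corBA}
Every ergodic invariant measure of dimension greater than $d-1$ on a self-affine set in $\R^d$ gives measure zero to $\BA_d$ and to each of its weighted versions. So does every Gibbs measure on a self-affine set that does not lie in a quadric.
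\end{corollary}

The threshold $d-1$ is sharp, as Lebesgue measure on a cube in a rational hyperplane shows.

\begin{corollary}\label{corHost}
\begin{enumerate}[(i)]
\item Let $A$ be an integer matrix whose eigenvalues all have modulus greater than $1$. For every ergodic $A$-invariant measure on $\R^d/\Z^d$ of dimension greater than $d-1$, and every weight $\mathbf r$, almost every point is of $\mathbf r$-generic type.
\item Let $p\ge2$ be an integer. For every ergodic $\times p$-invariant measure of positive entropy, the orbit of almost every point under the Gauss map equidistributes for the Gauss measure.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $E$ be a set of representatives of $\Z^d/A\Z^d$ and put $\phi_v(x)=A^{-1}(x+v)$. Modulo $\Z^d$, the coding map is onto the torus and intertwines $\sigma$ with $A$. So the given measure lifts to an ergodic $\PP$, and Example \ref{ex}(a) gives (i). For $d=1$, positive entropy means positive dimension, and generic type implies equidistribution under the Gauss map \cite{SW}. This gives (ii).
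\end{proof}

Here is the idea of the proof of Theorem \ref{main}. If the theorem fails, then by Borel--Cantelli the probability of misbehaving during the first $T$ digits is sometimes at least $T^{-1/5}$. By shift invariance, some sequence then misbehaves when read from many different starting positions. This yields many trajectories driven by \emph{the same digits}, which replace the resampled trajectories of a random walk. We show that any two of them rarely stay close along a piece of the fractal of depth $l$: the probability is exponentially small in $l$. Exponentially many trajectories that are separated at depth $l$ must separate from one another at a positive proportion of all depths. So some pair separates at a depth where the measure branches. That pair produces invariance under a unipotent subgroup, and Ratner's theorem finishes the proof.

Several ingredients are borrowed. Obtaining unipotent invariance from shearing is Ratner's idea \cite{Ratner}, and our use of it follows Lindenstrauss \cite{Lin} and Benoist--Quint \cite{BQ}. For $\times p$, our trajectories are Hecke translates of one another, as in \cite{EFS}. Lemma \ref{cover} is a form of Dani--Margulis linearization \cite{DM}, the flag argument in Lemma \ref{step} is that of Kleinbock--Margulis \cite{KM}, and the passage from one depth to a larger one resembles a construction in \cite{BNY}. The number field obstruction excluded in Section \ref{secavoid} also appears in work of Shah and Yang \cite{ShY}.

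\medskip
\noindent\textbf{Outline of the paper.} Section \ref{secpoly} contains estimates for polynomials. In Section \ref{secavoid} we show that trajectories avoid the cusp, certain algebraic obstructions, and each other. Section \ref{secrigid} proves a rigidity statement for their limit measures, and Section \ref{secproof} deduces Theorem \ref{main}. The appendix, which is independent of the rest, answers the last question of \cite{DFSU}.

\medskip
\noindent\textbf{Convention.} We fix $\Phi$, $\PP$ and $\mathbf r$. The notation $A\lesssim B$ means $A\le CB$, with $C$ independent of the variables $l,n,T,\omega$ and of the starting positions. We write $|\cdot|$ for the Euclidean norm of vectors, multivectors and matrices.

\section{Polynomials along the coding tree}\label{secpoly}

Choose a norm contracted by $\Phi$, and a closed ball $\BB$ for this norm, centred at $0$, with $\phi_i(\BB)\subset\BB$ for all $i$. Fix $0<\lambda\le\rho<1$ with $\lambda\BB\subset A_i\BB\subset\rho\BB$. A \emph{quadratic map} is a polynomial map of degree at most $2$ from $\R^d$ to a Euclidean space. For such a map put
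\[
\|F\|=\sup_\BB|F|,\qquad\|F\|_n=\|F\circ\phi_{\omega|n}\| .
\]
By equivalence of norms in finite dimension, there is $C_0>1$ with
\begin{equation}\label{lip}
C_0^{-1}\|F\|\le\|F\circ\phi_i\|\le\|F\|,
\end{equation}
and the oscillation of $F$ on $\phi_w(\BB)$ is $\lesssim\rho^{|w|}\|F\|$.

By nondegeneracy, the norm of $L^2(\pi_*\PP_\omega)$ is uniformly comparable to $\|\cdot\|$ on real quadratic polynomials, for all $\omega$ in a set of positive measure. Hence there are $\delta\in(0,1)$, $n_0\in\N$ and a set $\Sigma_0$ of measure $\beta_0>0$, depending only on $\omega^-$, such that
\begin{equation}\label{good}
\PP_\omega\{\xi:\ |F|\ge\delta\|F\|\text{ on }\phi_{\xi|n_0}(\BB)\}\ge\delta
\end{equation}
for all $\omega\in\Sigma_0$ and all quadratic maps $F$. For a small $\vartheta>0$, to be fixed later, let $\Omega_l$ be the set of $\omega$ such that
\[
\big|\#\{1\le i\le j:\sigma^{-i}\omega\in\Sigma_0\}-\beta_0j\big|\le\vartheta\max(j,l)\quad\text{for all }j\ge0 .
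\]
These sets depend only on $\omega^-$ and increase with $l$. By the ergodic theorem, $\PP(\Omega_l)\to1$. Let $\cB_n$ be the $\sigma$-algebra generated by $(\omega_j)_{j\le n}$.

\begin{lemma}\label{remez}
There is $\alpha\in(0,1)$ with the following property. Let $B_2\ge1$ and $\kappa'>0$, and let $\vartheta$ be small enough in terms of them. Suppose that $l$ is large, $0\le s\le n\le s+B_2l$ and $\eps\le e^{-\kappa'l/2}$. Then for every $\cB_s$-measurable choice of a nonzero quadratic map $F$,
\[
\PP\big(\sigma^n\omega\in\Omega_l,\ \|F\|_n\le\eps\|F\|_s\ \big|\ \cB_s\big)\lesssim\eps^\alpha .
\]
\end{lemma}

\begin{proof}
Let $k$ be the largest integer with $\delta C_0^{-k}>\eps$. On the event in question, \eqref{lip} gives $n>s+k$. So at least $\beta_0k-2\vartheta B_2l\ge\beta_0k/2$ of the positions $j\in[s,s+k)$ have $\sigma^j\omega\in\Sigma_0$. Select such positions greedily, at least $n_0$ apart. They are stopping times, and there are at least $\beta_0k/(2n_0)$ of them.

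At each selected $j$, by \eqref{good}, with conditional probability at least $\delta$ the next $n_0$ digits force
\[
|F(\pi\omega)|\ge\delta\|F\|_j\ge\delta C_0^{-k}\|F\|_s>\eps\|F\|_s .
\]
This is incompatible with $\|F\|_n\le\eps\|F\|_s$. So the probability is $\lesssim(1-\delta)^{\beta_0k/(2n_0)}\lesssim\eps^\alpha$.
\end{proof}

By conditioning on its value, $s$ may also be a stopping time.

\begin{lemma}\label{cover}
Keep these assumptions, and condition on $\cB_s$. Let $\mathcal F$ be a countable family of quadratic maps, all with $\|F\|_s>1$. Let $s\le j\le n$ and let $\mathcal A\subset\sigma^{-n}\Omega_l$ be an event. Suppose that at each $\omega\in\mathcal A$ some $F\in\mathcal F$ has $\|F\|_j\le\eps$, and at most $N$ members of $\mathcal F$ have $\|F\|_j\le1$. Then $\PP(\mathcal A\,|\,\cB_s)\lesssim N\eps^\alpha$.
\end{lemma}

\begin{proof}
For $\omega\in\mathcal A$ choose $F$ with $\|F\|_j\le\eps$. Let $i\le j$ be least with $\|F\|_i\le1$, and let $J$ be the cylinder $[\omega|i]$. Then $i>s$, so $\|F\|_i>1/C_0$. By Lemma \ref{remez}, the points assigned to a given pair $(F,J)$ form a proportion $\lesssim\eps^\alpha$ of $J$. (The factor $C_0$ in $\eps$ is harmless in that lemma.)

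Suppose that a sequence lies in the cylinders of several pairs. Then their maps $F$ are distinct and their cylinders are nested. The smallest cylinder contains a point of $\mathcal A$, and at that point all of these maps have $\|F\|_j\le1$. So the cylinders overlap at most $N$ times, and the lemma follows by summing.
\end{proof}

\section{Avoiding the cusp and the algebraic obstructions}\label{secavoid}

Write $\R^{d+1}=\R^d\oplus\R e_0$, and split matrices into blocks $M_{11},M_{12},M_{21},M_{22}$ accordingly. Then
\begin{equation}\label{block}
u(x')Mu(-x)=\begin{pmatrix}M_{11}+x'M_{21}&M_{12}+M_{22}x'-M_{11}x-(M_{21}x)x'\\M_{21}&M_{22}-M_{21}x\end{pmatrix}.
\end{equation}
Also $a_tu(x)a_{-t}=u(D_tx)$, where $D_t=\diag(e^{(1+r_j)t})$. Put $r=\min_jr_j$.

Let $Y$ be the space of triples $y=(\omega,L,\zeta)$, where $\omega\in\Sigma$, $L$ is a $d\times d$ matrix with $\|L\|=\|I\|$, and $\zeta\in X$. We say that $y$ \emph{lies over} $\omega$, and we call $(\omega^-,L,\zeta)$ the \emph{past} of $y$. Define $\tau=\tau(y)$ by $\|D_\tau LA_{\omega_1}\|=\|I\|$. This is a continuous function with values in an interval $[\tau_0,\tau_1]\subset(0,\infty)$. Put
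\[
Sy=\big(\sigma\omega,\ D_\tau LA_{\omega_1},\ a_\tau u(Lv_{\omega_1})\zeta\big),\qquad z(y)=u(L\pi\omega)\zeta .
\]
Then $S$ is a homeomorphism and $z(Sy)=a_\tau z(y)$. Knowing the past of $Sy$ is equivalent to knowing $\omega_1$ and the past of $y$. For $l\ge0$ define the affine map
\[
\psi_l=\psi_l^y=L\circ(\phi_{\omega_{1-l}}\circ\dots\circ\phi_{\omega_0})^{-1}.
\]
The set $\psi_l(\BB)$ contains $0$ and has diameter $\gtrsim\rho^{-l}$. The lattices $u(\psi_l(x))\zeta$, $x\in\BB$, form the \emph{plaque of depth $l$} of $y$. Direct computation gives
\begin{equation}\label{equiv}
\psi_l=\psi_{l+1}\circ\phi_{\omega_{-l}},\qquad u(\psi^{Sy}_{l+1}(x))\zeta(Sy)=a_\tau u(\psi_l^y(x))\zeta(y).
\end{equation}

For $k\ge0$ let $y^k=y^k(\omega)=S^k(\sigma^{-k}\omega,I,\Z^{d+1})$. This point lies over $\omega$, and it describes the trajectory obtained by starting to read $\omega$ at position $-k$. Let $w=\omega_{1-k}\cdots\omega_0$, and define $t_n$ by $\|D_{t_n}A_wA_{\omega|n}\|=\|I\|$. Then for $l\le n$ the plaque of depth $l$ of $S^ny^k$ is
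\begin{equation}\label{plaque}
x\mapsto a_{t_n}u(\phi_w\phi_{\omega|n-l}(x))\Z^{d+1}.
\end{equation}

For a subspace $V$ spanned by vectors of a lattice, let $\bv_V$ be the wedge product of a basis of the lattice points in $V$. We call such $V$ \emph{rational}, and \emph{proper} if $0<\dim V<d+1$. An \emph{endomorphism} of $\zeta$ is a matrix $M$ with $M\zeta\subset\zeta$. For small constants $\kappa,\kappa'>0$ and $l\in\N$, put $R=e^{\kappa l}$ and $R'=e^{\kappa'l}$, and define the following sets.
\begin{itemize}
\item $y\in\cC_l$ if, for some $0\le h\le l$, the lattice $a_{-h}\zeta$ has a nonzero vector shorter than $1/R$.
\item $y\in\cV_l$ if $N_l(V):=\|u(\psi_l)\bv_V\|<R$ for some proper $\zeta$-rational $V$.
\item $y\in\cE_l$ if $\zeta$ has a nonscalar endomorphism with $|M|<R$ and $|M_{21}|<\rho^l$.
\item For $y,y'$ over the same $\omega$, $(y,y')\in\cW_l$ if some $M\in G$ satisfies $M\zeta=\zeta'$ and $\|u(\psi'_{2l})Mu(-\psi_{2l})\|<R'$.
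\end{itemize}
Let $\cH_l$ be the set of pairs $(y,y')$ with $y\in\cC_l\cup\cV_l\cup\cE_l$ or $(y,y')\in\cW_l$. All these sets are open and depend only on pasts.

\begin{proposition}\label{avoid}
One can choose $\kappa,\kappa',\vartheta$ and $c>0$ so that the following holds for every large $l$. Outside an event whose probability is exponentially small in $T$, for all distinct $k,k'\le T^{1/4}$,
\[
\#\{0\le n<T:\ \sigma^n\omega\in\Omega_l,\ (S^ny^k,S^ny^{k'})\in\cH_l\}\le e^{-cl}T .
\]
\end{proposition}

We begin with some geometry of numbers.

\begin{lemma}\label{geom}
For each $m\ge1$ there is $m'$ such that the following hold if $\kappa$ is small enough, $l$ is large and $y\notin\cC_l$.
\begin{enumerate}[(i)]
\item Let $V$ be a proper $\zeta$-rational subspace of dimension $p$ with $|\bv_V|\le R^m$. Write $\bv_V=\bb+\ba\wedge e_0$, with $\bb\in\bigwedge^p\R^d$ and $\ba\in\bigwedge^{p-1}\R^d$. Then $|\ba|\ge R^{-m'}$.
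\item If $V,W$ are proper $\zeta$-rational subspaces with $N_l(V),N_l(W)\le R^m$, then $V\cap W\ne0$ and $N_l(V\cap W)\lesssim R^{d+1}N_l(V)N_l(W)$.
\item The number of endomorphisms of $\zeta$ with spectral radius at most $R$, $|M|\le R^m$ and $|M_{21}|\le R^m\rho^l$ is $\lesssim R^{(d+1)^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Minkowski's theorem, every subgroup of $a_{-h}\zeta$ has covolume $\gtrsim R^{-(d+1)}$ for $0\le h\le l$.

(i) Take $h=(m+d+2)\kappa l/r$, which is at most $l$. Then
\[
R^{-(d+1)}\lesssim|a_{-h}\bv_V|\le e^{-rh}R^m+e^h|\ba|=R^{-(d+2)}+e^h|\ba|,
\]
and (i) follows.

(ii) Choose $v\in\psi_l(\BB)$ with $|v|\gtrsim\rho^{-l}$. We have $|\ba\wedge v|=|u(v)\bv_V-\bv_V|\le2R^m$. The multivector $\ba$ represents $V\cap\R^d$, so by (i) the unit vector $v/|v|$ is within $O(\rho^lR^{m+m'})$ of $V$. The same is true for $W$. If $V\cap W=0$, this gives
\[
R^{-(d+1)}\lesssim|\bv_V\wedge\bv_W|\lesssim\rho^lR^{3m+m'},
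\]
which is false for small $\kappa$.

In every lattice the covolumes satisfy $|\bv_{V\cap W}||\bv_{V+W}|\le|\bv_V||\bv_W|$. Apply this at each point of the plaque. For affine maps $F,F'$ we have $\|F\|\|F'\|\lesssim\sup_\BB|F||F'|$. Hence $N_l(V\cap W)N_l(V+W)\lesssim N_l(V)N_l(W)$. Finally $N_l(V+W)\gtrsim R^{-(d+1)}$.

(iii) The characteristic polynomial $\chi$ of $M$ has integer coefficients and roots of modulus at most $R$. So there are $\lesssim R^{(d+1)^2}$ possibilities for $\chi$. The last row of $M_{22}I-M$ is $(-M_{21},0)$, so $|\chi(M_{22})|\lesssim\rho^lR^{m(d+1)}$. Thus $M_{22}$ is within $O(\rho^{l/(d+1)}R^m)$ of a root of $\chi$.

Suppose that two distinct endomorphisms give the same root, and let $M'$ be their difference. By Minkowski's second theorem, $\zeta$ has $d+1$ independent vectors of length $\lesssim R^d$. One of them is sent by $M'$ to a nonzero vector of $\zeta$, of length $\lesssim R^{m+d}$ and with last coordinate $\lesssim\rho^{l/(d+1)}R^{m+d}$. For small $\kappa$ this contradicts (i), applied with $m+d+1$ in place of $m$.
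\end{proof}

The next lemma says that trouble at depth $l$ is unlikely, unless there is also trouble at a larger depth.

\begin{lemma}\label{step}
One can choose $\kappa,\kappa',\vartheta,c_1>0$ and integers $B,B_1\ge3$ with the following property. Put $B_2=BB_1$. Fix $k\ne k'$, and let $H(n,l)$ be the event $(S^ny^k,S^ny^{k'})\in\cH_l$ if $n\ge B_1l$, and the empty event otherwise. If $l$ is large and $n\ge\max(k^2,k'^2)$, then
\[
\PP\big(\sigma^{-n}\Omega_l\cap H(n,l)\setminus H(n,Bl)\ \big|\ \cB_{\max(0,n-B_2l)}\big)\le e^{-c_1l}.
\]
\end{lemma}

\begin{proof}
Put $m_d=1$ and $m_{p-1}=4m_p+d+2$. Choose $m_*$ with $\alpha(m_*-1)\ge(d+1)^2+1$, and let $m=2m_1+m_*+1$. Choose $\kappa$ small enough for Lemma \ref{geom}, and so that $R^m\le\rho^{-l}$. Put $\kappa'=\kappa/(2d+3)$ and choose $B>\max(m,2/\kappa)$. We choose $B_1$ in Step 1, and then $\vartheta$ by Lemma \ref{remez}.

We may assume that $n\ge B_1l$. Let $s=n-2Bl$ if $n\ge B_2l$, and $s=0$ otherwise. Condition on $\cB_s$. Let $w,t_n$ and $w',t_n'$ be the words and times in \eqref{plaque} for $k$ and $k'$. The integer parts $t=\lfloor t_n\rfloor$ and $t'=\lfloor t_n'\rfloor$ can take only $O(l)$ values each. So it is enough to find an exponentially small bound for the part $\mathcal A$ of our event on which $t$ and $t'$ take given values. Assume that $\mathcal A$ is nonempty.

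For proper $\Z^{d+1}$-rational $V$, nonscalar integer matrices $M$, and $\gamma\in\SL_{d+1}(\Z)$, define
\begin{align*}
F_V(x)&=a_tu(\phi_wx)\bv_V,\\
F_M(x)&=a_tu(\phi_wx)Mu(-\phi_wx)a_{-t},\\
F_\gamma(x)&=a_{t'}u(\phi_{w'}x)\gamma u(-\phi_wx)a_{-t}.
\end{align*}
These are quadratic maps. By \eqref{plaque}, on $\mathcal A$ their norms $\|\cdot\|_{n-j}$ agree, up to bounded factors, with the corresponding norms on plaques of depth $j$.

\smallskip
\emph{Step 1. For all $V,M,\gamma$ we have}
\begin{equation}\label{top}
\|F_V\|_s\gtrsim R^B,\qquad\|F_M\|_s>R^{m_*},\qquad\|F_\gamma\|_s>R'^2 .
\end{equation}
Suppose first that $n\ge B_2l$, and take a point of $\mathcal A$. There $H(n,Bl)$ fails. The first and third bounds follow from the failure of $\cV_{Bl}$ and $\cW_{Bl}$. If $\|F_M\|_s\le R^{m_*}$, then $M$ gives an endomorphism of $\zeta$ of norm $\lesssim R^{m_*}$. By the upper left entry of \eqref{block}, on the plaque of depth $2Bl$, its lower left block is $\lesssim R^{m_*}\rho^{2Bl}$. This contradicts the failure of $\cE_{Bl}$.

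Now suppose that $s=0$. We have $t\ge\tau_0n-1$ and $|w|,|w'|\le\sqrt n$. The $\bigwedge^p\R^d$ component of $u(x)\bv_V$ and the upper right block of $u(x)Mu(-x)$ are nonzero polynomials in $x$ with integer coefficients. Hence $\|F_V\|$ and $\|F_M\|$ are $\gtrsim\lambda^{2\sqrt n}e^{rt}$. Since $n\ge B_1l$, this suffices if $B_1$ is large.

If $\|F_\gamma\|\le R'^2$, then the upper right block of $u(\phi_{w'}x)\gamma u(-\phi_wx)$ has coefficients $\lesssim R'^2e^{-t}$. For large $B_1$ this is exponentially small in $n$. By \eqref{block} its quadratic term is $-(\gamma_{21}A_wx)A_{w'}x$, so the integer vector $\gamma_{21}$ is zero. Then $\gamma_{22}=\pm1$ and $|\det\gamma_{11}|=1$, and the linear term gives $\gamma_{11}A_wA_{w'}^{-1}=\pm I+o(1)$. But one of $w,w'$ is a proper suffix of the other. So $|\det A_wA_{w'}^{-1}|$ is at most $\rho^d$ or at least $\rho^{-d}$, a contradiction.

\smallskip
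We now estimate the four parts of $\mathcal A$ given by $\cC_l$, $\cV_l\setminus\cC_l$, $\cE_l\setminus\cC_l$ and $\cW_l\setminus\cE_l$.

\smallskip
\emph{Step 2: $\cC_l$.} Fix an integer $0\le h\le l+1$ and put $F_V^h=a_{-h}F_V$. By \eqref{top}, $\|F_V^h\|_s\gtrsim e^{-l}R^B\ge e^l$. We build a flag of rational subspaces, starting from $0\subset\R^{d+1}$. At each level $j=s+1,\dots,n$, as long as some $V$ strictly between consecutive members of the flag has $\|F^h_V\|_j<1$, add the first such $V$ in a fixed enumeration. At most $d$ subspaces are added. Each is chosen at a stopping time $j$, and by \eqref{lip} it has $\|F^h_V\|_j\ge1/C_0$.

On $\phi_{\omega|n}(\BB)$ each $|F_V^h|$ is constant up to a bounded factor. Suppose that at some point of this set the lattice $a_{t-h}u(\phi_wx)\Z^{d+1}$ has a nonzero vector $v$ of length $\lesssim1/R$. Take consecutive members $V'\subset V''$ of the final flag such that $v$ comes from $V''\setminus V'$, and let $V$ be spanned by $V'$ and the integer vector giving $v$. The covolume of $V'$ is $\lesssim1$, so that of $V$ is $\lesssim1/R$. Therefore $V$ is proper and cannot lie strictly between $V'$ and $V''$. So $V$ is one of the added subspaces, and $\|F_V^h\|_n\lesssim1/R$. By Lemma \ref{remez} this has probability $\lesssim R^{-\alpha}$. Now sum over $h$.

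\smallskip
\emph{Step 3: $\cV_l\setminus\cC_l$.} Let $p$ be the least dimension of a proper rational $V$ with $N_l(V)\le R^{m_p}$. Then $V$ is the only subspace of dimension $p$ with $N_l\lesssim R^{2m_p}$. Indeed, by Lemma \ref{geom}(ii), a second one would meet $V$ in a nonzero subspace of smaller dimension with $N_l\le R^{4m_p+d+2}$, contrary to minimality. For each $p$, apply Lemma \ref{cover} to the maps $R^{-2m_p}F_V$ with $\dim V=p$, with $j=n-l$ and $N=1$. The probability is $\lesssim R^{-\alpha}$.

\smallskip
\emph{Step 4: $\cE_l\setminus\cC_l$.} Apply Lemma \ref{cover} with $j=n$ to the maps $R^{-m_*}F_M$, where $M$ has spectral radius at most $R$ and the constant lower left block of $F_M$ is $\lesssim\rho^l$. We may take $\eps\asymp R^{1-m_*}$, and $N\lesssim R^{(d+1)^2}$ by Lemma \ref{geom}(iii). The probability is $\lesssim R^{-1}$.

\smallskip
\emph{Step 5: $\cW_l\setminus\cE_l$.} Apply Lemma \ref{cover} with $j=n-2l$ to the maps $R'^{-2}F_\gamma$, with $\eps\asymp1/R'$. We claim that $N\le2$. If $\|F_\gamma\|_j\le R'^2$, then $\gamma$ gives $M\in G$ with $M\zeta=\zeta'$, $|M|\lesssim R'^2$ and, by \eqref{block}, $|M_{21}|\lesssim R'^2\rho^{2l}$. For two such matrices $M,\widetilde M$, the endomorphism $M^{-1}\widetilde M$ of $\zeta$ has norm $\lesssim R'^{2d+2}$ and lower left block $\lesssim R'^{2d+2}\rho^{2l}$. Outside $\cE_l$ it must be $\pm I$. So the probability is $\lesssim R'^{-\alpha}$.
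\end{proof}

\begin{proof}[Proof of Proposition \ref{avoid}]
Fix $k,k'$ and put $\eps=e^{-c_1l/4}$. Suppose that at least $\eps T$ integers $n\in[\sqrt T,T)$ are counted. For each of them let $l_n$ be the largest number of the form $B^jl$ for which $H(n,l_n)$ occurs. Then the event of Lemma \ref{step} occurs for $(n,l_n)$. By Vitali's lemma, some of the intervals $(n-B_2l_n,n]$ are disjoint and have $\sum l_n\ge\eps T/(3B_2)$.

The event attached to $(n,l_n)$ is $\cB_n$-measurable. So, by successive conditioning, a prescribed disjoint family occurs with probability at most $\prod e^{-c_1l_n}$. The sum over all such families is at most
\[
e^{-c_1\eps T/(6B_2)}\Big(1+\sum_{j\ge0}e^{-c_1B^jl/2}\Big)^T\le\exp\Big(-T\Big(\frac{c_1\eps}{6B_2}-2\eps^2\Big)\Big).
\]
For large $l$ this is exponentially small in $T$. Sum over $k,k'$ and take $c=c_1/5$.
\end{proof}

\section{Stationary measures}\label{secrigid}

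\begin{definition}
An $S$-invariant probability measure $\nu$ on $Y$ is \emph{stationary} if its projection to $\Sigma$ is $\PP$, and the conditional law of $\omega^+$ given the past of $y$ is $\PP_\omega$.
\end{definition}

By invariance, it is enough to check the second condition for the first digit $\omega_1$. The aim of this section is the following result, in which $c$ is the constant of Proposition \ref{avoid}.

\begin{proposition}\label{rigid}
Let $\nu$ be stationary, with $\nu(\cE_l)\to0$. Suppose that for each $N$ there is a probability measure $\nu^{(N)}$ on $N$-tuples of points of $Y$ lying over a common $\omega$, with all marginals equal to $\nu$, such that for all large $l$ (independently of $N$)
\begin{equation}\label{sep}
\nu^{(N)}\big((y_i,y_j)\in\cW_l\text{ for some }i\ne j\big)\le N^2e^{-cl}+1-\PP(\Omega_l).
\end{equation}
Then for every $f\in C_c(X)$,
\[
\int\!\!\int_0^{\tau(y)}f(a_tz(y))\,dt\,d\nu(y)=\int\tau\,d\nu\int f\,dm_X .
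\]
\end{proposition}

Fix a stationary $\nu$. Form the suspension
\[
\widehat Y=\{(y,t):-\tau(S^{-1}y)<t\le0\},
\]
with the normalized measure $\hat\nu\propto\nu\otimes dt$ and the flow obtained by identifying $(y,t)$ with $(Sy,t-\tau(y))$. Put $\hat z=a_tz(y)$. Flowing for time $s$ multiplies $\hat z$ by $a_s$. We have to show that the law of $\hat z$ is $m_X$.

For a word $w$ let $q_{n,w}(y)=\PP_{\sigma^{-n}\omega}[w]$. When this is positive, let $\theta_{n,w}(y)$ be the law of $u(\psi_n(\pi\xi))\zeta$, where $\xi$ has law $\PP_{\sigma^{-n}\omega}$ conditioned on $[w]$. We metrize weak convergence of probability measures on $X$ by a bounded metric.

\begin{lemma}\label{mart}
For $\nu$-almost every $y$ there is a probability measure $\eta_y$ on $X$ such that, for every word $w$,
\[
q_{n,w}(y)\dist(\theta_{n,w}(y),\eta_y)\to0\qquad(n\to\infty).
\]
Moreover $\eta_{Sy}=a_\tau\eta_y$, and $a_t\eta_y$ is the conditional law of $\hat z$ given a sub-$\sigma$-algebra of $\widehat Y$.
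\end{lemma}

\begin{proof}
Let $\cG_0$ be generated by $t$ and the past of $y$. Let $\cG_s$ be generated by the same data for the point reached by flowing back for time $s$. These $\sigma$-algebras decrease in $s$. The inequalities defining $\widehat Y$ involve only the past, so $\omega^+$ has conditional law $\PP_\omega$ given $\cG_0$.

Let $n(s)$ be the number of digits read during the last $s$ units of time. By \eqref{equiv}, the law of $\hat z$ given $\cG_s$ is $a_t\theta_{n(s),\emptyset}(y)$. Let $s$ run through the positive multiples of $h=\tau_0/2$, so that $n(s)$ takes every large integer value. By reverse martingale convergence, $a_t\theta_{n,\emptyset}(y)$ converges to the law of $\hat z$ given $\bigcap_s\cG_s$. By Fubini's theorem this defines $\eta_y$, and equivariance follows from \eqref{equiv}.

Fix $j\in\N$ and $f\in C_c(X)$, and put $f_s=\mathbb E(f(\hat z)\,|\,\cG_s)$. Choose a multiple $b\ge j\tau_1$ of $h$. The first $j$ digits read after time $-s$ are $\cG_{s-b}$-measurable. By orthogonality,
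\[
\mathbb E\sum_{|w|=j}q_{n(s),w}\,\big|(\theta_{n(s),w}-\theta_{n(s),\emptyset})(f\circ a_t)\big|^2\le\|f_{s-b}\|_2^2-\|f_s\|_2^2 .
\]
The right side telescopes, so it is summable over $s$. Hence the sum under the expectation tends to $0$ almost surely. Let $f$ range over a countable dense set.
\end{proof}

Call a measure on $X$ \emph{unipotent} if it is invariant under a nontrivial unipotent one-parameter subgroup of $G$.

Suppose that $y,y'$ lie over the same $\omega$ and are close to each other. Let $M\in G$ be the element near $I$ with $M\zeta=\zeta'$, and define the quadratic maps
\[
\Delta_n(x)=\Delta_n^{y,y'}(x)=u(\psi_n'(x))Mu(-\psi_n(x)).
\]
Thus $\Delta_n(x)$ carries the point $x$ of one plaque to the point $x$ of the other. By \eqref{equiv} and \eqref{lip},
\begin{equation}\label{growth}
\|\Delta_{n+1}-I\|\le C_0\|\Delta_n-I\| .
\end{equation}

\begin{lemma}\label{drift}
Let $\Sigma_1\subset\Sigma$ be a compact set, depending only on $\omega^-$, on which $\omega\mapsto\PP_\omega$ is continuous and no $\pi_*\PP_\omega$ is carried by a quadric. Let $Y_1\subset Y$ be a compact set on which $\eta$ is continuous, the convergence in Lemma \ref{mart} is uniform for each $w$, and no $\eta_y$ is unipotent. Then there are $\eps_0\in(0,\frac12)$ and $\eps_1>0$ such that
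\[
\|\Delta_n^{y,y'}-I\|\notin[\eps_0,C_0\eps_0]
\]
whenever $y,y'\in Y_1$ lie over the same $\omega$, $\dist(y,y')<\eps_1$ and $\sigma^{-n}\omega\in\Sigma_1$.
\end{lemma}

\begin{proof}
First, there is $\eps_0$ such that no $\eta_y$ with $y\in Y_1$ is invariant under a unipotent $g$ with $0<|g-I|\le C_0\eps_0$. Otherwise take such $y_i$ and $g_i\to I$, with $y_i\to y$ and $\log g_i/|\log g_i|\to Z$. Then $Z$ is a nonzero nilpotent matrix. Each $\exp(sZ)$ is a limit of powers of $g_i$, so it preserves $\eta_y$. This is a contradiction.

Suppose that no $\eps_1$ works. Take offending data $y_i,y_i',n_i$, lying over $\omega^{(i)}$, with $y_i,y_i'\to y\in Y_1$. For fixed $n$ we have $\Delta_n\to I$ along this sequence, so $n_i\to\infty$. Passing to a subsequence, we may assume that $\sigma^{-n_i}\omega^{(i)}\to\tilde\omega\in\Sigma_1$, and that $\Delta_{n_i}$ converges to a quadratic map $\Delta:\R^d\to G$ with $\eps_0\le\|\Delta-I\|\le C_0\eps_0$.

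We claim that every $\Delta(x)$ is unipotent. Each $\Delta_{n_i}$ takes the value $M_i\to I$ at some point of $\BB$, so $\Delta$ takes the value $I$. By \eqref{block},
\[
\Delta(x)=\begin{pmatrix}I+P(x)&*\\0&1-\ell(x)\end{pmatrix},
\]
where $P$ and $\ell$ are affine in $x$ and $P(x)$ has rank at most $1$. Taking determinants gives $(1+\tr P(x))(1-\ell(x))=1$ for all $x$. So both affine factors are constant, and hence equal to $1$. Thus $\ell=0$, and $P(x)$ is nilpotent, having rank at most $1$ and trace $0$. This proves the claim.

Since $\pi_*\PP_{\tilde\omega}$ is not carried by a quadric, there is $\xi$ in the support of $\PP_{\tilde\omega}$ with $g:=\Delta(\pi\xi)\ne I$. Fix $j$ and let $w=\xi|j$. Then $q_{n_i,w}\to\PP_{\tilde\omega}[w]>0$. So $\theta_{n_i,w}(y_i)$ and $\theta_{n_i,w}(y_i')$ both converge to $\eta_y$.

These two measures are images of one and the same measure on $[w]$. Corresponding lattices differ by a value of $\Delta_{n_i}$ on $\phi_w(\BB)$, and such a value is within $O(\rho^j)+o(1)$ of $g$. Test against $f\in C_c(X)$, and let $i\to\infty$ and then $j\to\infty$. We obtain $g\eta_y=\eta_y$, contrary to the choice of $\eps_0$.
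\end{proof}

\begin{lemma}\label{unip}
Under the hypotheses of Proposition \ref{rigid}, $\eta_y$ is unipotent for $\nu$-almost every $y$.
\end{lemma}

\begin{proof}
Let $C_1$ be such that the unit ball in the space of matrix-valued quadratic maps can be covered by $C_1$ sets of diameter less than $1/(4C_0)$. Choose $\eps>0$ with $C_1^{2\eps}<e^{c/8}$. By Lusin's theorem, choose $\Sigma_1$ as in Lemma \ref{drift} with $\PP(\Sigma_1)>1-\eps/2$.

Suppose that the lemma is false. By the theorems of Lusin and Egorov there is a set $Y_1$ as in Lemma \ref{drift}, with $\beta=\nu(Y_1)>0$. By the ergodic theorem we may also arrange that, for all large $l$ and all $y\in Y_1$,
\begin{equation}\label{few}
\#\{1\le n\le2l:\sigma^{-n}\omega\notin\Sigma_1\}\le2\eps l .
\end{equation}
Take $\eps_0,\eps_1$ from Lemma \ref{drift}. Shrink $\eps_1$ so that, within any subset of $Y_1$ of diameter less than $\eps_1$, we have $\|\Delta_0-I\|<\eps_0$ and the matrices $M$ compose consistently. Cover $Y_1$ by $J$ such subsets.

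Let $l$ be large and $N=\lfloor e^{cl/4}\rfloor$. With $\nu^{(N)}$-probability at least $\beta/2$, at least $\beta N/2$ of the $N$ points lie in $Y_1$. The right side of \eqref{sep} tends to $0$. So we can find $N'\ge\beta N/(2J)$ points in one of the $J$ subsets, lying over the same $\omega$, no two of which form a pair in $\cW_l$.

Let $N_n$ be the least number of groups into which these points can be divided so that $\|\Delta_n-I\|<\eps_0$ for all pairs within each group. Then $N_0=1$ and $N_{2l}=N'$. If $\sigma^{-(n+1)}\omega\in\Sigma_1$, then \eqref{growth} and Lemma \ref{drift} show that the same groups work for $n+1$. So in this case $N_{n+1}\le N_n$.

In every case $N_{n+1}\le C_1N_n$. To see this, fix a point $y$ of a group, and divide the group into $C_1$ parts on each of which the maps $\Delta_n^{y,y'}$ differ by less than $\eps_0/(4C_0)$. Within one part, $\Delta_n^{y',y''}=\Delta_n^{y,y''}(\Delta_n^{y,y'})^{-1}$ is within $\eps_0/(2C_0)$ of $I$, and \eqref{growth} applies.

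By \eqref{few} we get $\beta N/(2J)\le N'\le C_1^{2\eps l}<e^{cl/8}$. This is false for large $l$.
\end{proof}

We use two standard theorems; see \cite{Ratner,Morris}. \emph{Ratner's theorem}: if $U\subset G$ is generated by unipotent one-parameter subgroups, then every $U$-ergodic probability measure on $X$ is the $H$-invariant measure on a closed orbit of a closed subgroup $H\supset U$. \emph{Borel's density theorem}: the Zariski closure of a lattice in a closed subgroup $H\subset G$ contains every unipotent one-parameter subgroup of $H$.

\begin{proof}[Proof of Proposition \ref{rigid}]
Write $z=z(y)$. Almost every $z$ has the following two properties.
\begin{enumerate}[(a)]
\item Every endomorphism of $z$ that preserves $\R^d$ is scalar.
\item No proper $z$-rational subspace is invariant under $\{a_t\}$.
\end{enumerate}
If (a) fails for $z$ then it fails for $\zeta$, so $y\in\cE_l$ for all large $l$. This has probability zero. If (b) fails, then the subspace has covolume proportional to $e^{bt}$ in $a_tz$. Here $b\ne0$, because no proper nonempty subcollection of $r_1,\dots,r_d,-1$ sums to zero. So $a_tz$ diverges in one direction of time, which has probability zero by Poincar\'e recurrence.

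Let $\mathfrak u_y$ be the span of the nilpotent elements in the Lie algebra of the stabilizer of $\eta_y$. It is nonzero by Lemma \ref{unip}. Call a space of matrices \emph{$z$-rational} if it is spanned by endomorphisms of $z$, and let $\mathfrak h_y\subset\mathfrak{sl}_{d+1}$ be the smallest such space containing $\mathfrak u_y$. Then $\mathfrak h_{Sy}=\Ad(a_\tau)\mathfrak h_y$. In the Grassmannian, $\Ad(a_t)\mathfrak h_y$ converges as $t\to\infty$ to a fixed point of the flow. By Poincar\'e recurrence, $\mathfrak h_y$ is almost surely equal to that fixed point. Hence the $z$-rational Lie algebra
\[
\mathfrak l=\{Z\in\mathfrak{gl}_{d+1}:[Z,\mathfrak h_y]\subset\mathfrak h_y\}
\]
contains the generator $Z_0$ of $\{a_t\}$.

By (b), the rational points of $\mathfrak l$ act irreducibly on $\Q z$. A matrix commuting with $Z_0$ preserves $\R^d$, so by (a) their commutant is $\Q$. By Wedderburn's theorem they generate the full matrix algebra. So $\mathfrak l$ acts irreducibly on $\R^{d+1}$.

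The eigenvalues of $\operatorname{ad}Z_0$ exceed $1$ on the upper right block, are less than $-1$ on the lower left block, and lie in $(-1,1)$ on the diagonal blocks. So $\mathfrak l=\mathfrak l_+\oplus\mathfrak l_0\oplus\mathfrak l_-$ accordingly. The subspaces $\mathfrak l_+e_0\oplus\R e_0$ and $\{v\in\R^d:\mathfrak l_-v=0\}$ are $\mathfrak l$-invariant. By irreducibility, $\mathfrak l$ contains both off-diagonal blocks, and these generate $\mathfrak{sl}_{d+1}$. Thus $\mathfrak h_y$ is a nonzero ideal, so $\mathfrak h_y=\mathfrak{sl}_{d+1}$.

By Lemma \ref{mart}, $\hat\eta=a_t\eta_y$ is a conditional law of $\hat z$. It follows that, for almost every value of $\hat\eta$ and $\hat\eta$-almost every lattice $z'$, the space $\mathfrak u$ attached to $\hat\eta$ lies in no proper $z'$-rational subspace of $\mathfrak{sl}_{d+1}$. Decompose $\hat\eta$ into ergodic components for the group $U$ generated by the unipotent one-parameter subgroups preserving it. By Ratner's theorem, almost every component is the invariant measure on a closed orbit $Hz'$, with $z'$ as above.

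The stabilizer of $z'$ in $H$ is a lattice in $H$. Its Zariski closure has a $z'$-rational Lie algebra, which contains $\mathfrak u$ by Borel density. So this stabilizer is Zariski dense in $G$. It normalizes the Lie algebra of $H$, which is therefore a nonzero ideal, and $H=G$. Hence $\hat\eta=m_X$ almost surely, and the law of $\hat z$ is $m_X$.
\end{proof}

\section{Proof of the main theorem}\label{secproof}

Fix $f\in C_c(X)$ and define a bounded continuous function on $Y$ by
\[
g(y)=\int_0^{\tau(y)}\Big(f(a_tz(y))-\int f\,dm_X\Big)dt .
\]
The sum $\sum_{n<T}g(S^ny^0(\omega))$ is the integral of $f-\int f\,dm_X$ along the trajectory of $u(\pi\omega)\Z^{d+1}$ up to time $t_T$. The times $t_T$ have increments in $[\tau_0,\tau_1]$, and $C_c(X)$ is separable. So it is enough to show that this sum is almost surely $o(T)$.

Suppose not. After replacing $f$ by $-f$ if necessary, there are $\eps>0$ and a set $\Sigma_*$ of positive measure, each point of which lies in
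\[
\mathrm{Bad}_T=\Big\{\omega:\sum_{n<T}g(S^ny^0(\omega))>\eps T\Big\}
\]
for infinitely many $T$ of the form $j^{10}$. Here we use that $g$ is bounded and $(j+1)^{10}/j^{10}\to1$.

For $i\in E$ put $p_i(\omega)=\PP_\omega[i]$, and choose continuous functions $p_{i,j}$ converging to $p_i$ in $L^1(\PP)$. By Egorov's theorem we may assume that the Birkhoff averages of each of the following functions converge uniformly on $\Sigma_*$: the indicators of cylinders, the indicators of the sets $\Omega_l$, and the functions $|p_i-p_{i,j}|$.

\smallskip
\emph{Many starting positions.} By Borel--Cantelli, for infinitely many $T=j^{10}$ we have $\PP(\mathrm{Bad}_T\cap\Sigma_*)\ge j^{-2}=T^{-1/5}$. Consider only these $T$, and put
\[
K_T(\omega)=\{0\le k\le T^{1/4}:\ \sigma^{-k}\omega\in\mathrm{Bad}_T\cap\Sigma_*\}.
\]
By invariance of $\PP$, the expected proportion of integers $k\in[0,T^{1/4}]$ that belong to $K_T(\omega)$ is at least $T^{-1/5}$. Hence
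\begin{equation}\label{many}
\PP\big(\#K_T(\omega)\ge\tfrac12T^{1/20}\big)\ge\tfrac12T^{-1/5}.
\end{equation}

Now consider two countable families of conditions on $\omega$.
\begin{enumerate}[(1)]
\item For each large $l$: the conclusion of Proposition \ref{avoid}.
\item For each $i\in E$, each $j\in\N$, and each $h$ in a countable dense set of compactly supported continuous functions of the past: for all $k\le T^{1/4}$,
\[
\Big|\sum_{n<T}h(S^ny^k)\big(\mathbf 1_{\omega_{n+1}=i}-p_i(\sigma^n\omega)\big)\Big|\le T/j .
\]
\end{enumerate}
The sum in (2) is a martingale with bounded increments. By Proposition \ref{avoid} and Azuma's inequality, each condition fails with probability exponentially small in $T$. By \eqref{many} and a diagonal argument, we can choose $\omega^T$ so that $\#K_T(\omega^T)\to\infty$ and each condition holds for $\omega^T$ once $T$ is large.

\smallskip
\emph{The limit measures.} Choose $n$ uniformly from $\{0,\dots,T-1\}$. Independently, choose $k_1,\dots,k_N$ uniformly from $K_T(\omega^T)$. Let $\nu_T^{(N)}$ be the law of
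\[
\big(S^ny^{k_1}(\omega^T),\dots,S^ny^{k_N}(\omega^T)\big).
\]
These points all lie over $\sigma^n\omega^T$, and they have a common law $\nu_T$ that does not depend on $N$. Since $k_1=o(T)$ and $\sigma^{-k_1}\omega^T\in\mathrm{Bad}_T$, we have
\begin{equation}\label{dev}
\int g\,d\nu_T\ge\eps-o(1).
\end{equation}
Since $\sigma^{-k_1}\omega^T\in\Sigma_*$, the averages of the functions listed above along $\sigma^n\omega^T$, $n<T$, converge to their $\PP$-integrals. The probability that two of the $k_i$ coincide tends to $0$. So condition (1) gives, for each large $l$,
\begin{gather*}
\limsup_T\nu_T(\cC_l\cup\cE_l)\le e^{-cl}+1-\PP(\Omega_l),\\
\limsup_T\nu_T^{(N)}\big((y_i,y_j)\in\cW_l\text{ for some }i\ne j\big)\le N^2e^{-cl}+1-\PP(\Omega_l).
\end{gather*}
By Mahler's criterion, the complement of $\cC_l$ is compact. So the measures are tight, and along a subsequence $\nu_T\to\nu$ and $\nu_T^{(N)}\to\nu^{(N)}$ for every $N$. The sets $\cE_l$ and $\cW_l$ are open, so $\nu(\cE_l)\to0$ and \eqref{sep} holds.

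The measure $\nu$ is $S$-invariant and projects to $\PP$. In condition (2), replace $p_i$ by $p_{i,j}$, pass to the limit in $T$, and then let $j\to\infty$. This gives $\int h\,(\mathbf 1_{\omega_1=i}-p_i)\,d\nu=0$ for all $h$ and $i$. So $\nu$ is stationary.

Proposition \ref{rigid} now gives $\int g\,d\nu=0$. This contradicts \eqref{dev}, and Theorem \ref{main} is proved.\qed

\section{Open questions}

\begin{question}
Can quadrics be replaced by hyperplanes in the definition of nondegeneracy?
\end{question}

\begin{question}
Does Theorem \ref{main} hold for real-analytic IFSes when $d\ge2$? For $d=1$ there are exceptions, such as the sets of continued fractions with bounded digits.
\end{question}

\begin{question}
Which rates of approximation hold almost everywhere for a general $\times p$-invariant ergodic measure of positive entropy? Our argument gives no rate of equidistribution.
\end{question}

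\appendix
\section{A line with exactly one badly approximable point}

The last question of \cite{DFSU} asks whether a fractal defined by a smooth dynamical system can meet $\BA_d$ in a nonempty set that does not have full dimension in it. This does happen, even for similarities: take a copy of the middle-thirds Cantor set in the line below, containing the exceptional point.

\begin{proposition}
There is a line in $\R^2$ that contains exactly one point of $\BA_2$.
\end{proposition}

\begin{proof}
By transference, $x\in\BA_2$ if and only if $|q|^2|q\cdot x+p|$ is bounded below over $q\in\Z^2\setminus\{0\}$ and $p\in\Z$. Let $\theta=2^{1/3}$. The point $x_0=(\theta,\theta^2)$ is badly approximable. For both facts see \cite{Schmidt}.

The number $\epsilon=\theta-1\in(0,1)$ is a unit of $\Z[\theta]$. Write $\epsilon^n=q_n\cdot x_0+p_n$. If $\epsilon'$ is a complex conjugate of $\epsilon$ over $\Q$, then $q_n$ is the image of $\epsilon'^n-\epsilon^n$ under a fixed real-linear isomorphism $\mathbb C\to\R^2$. Since $|\epsilon'|^2=1/\epsilon$, we get $|q_n|^2\epsilon^n\asymp1$. No positive power of $\epsilon'$ is real, for otherwise a power of $\epsilon$ would be a rational unit. So the directions of the $q_n$ are dense in the circle.

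For a unit vector $e$ put $s_n(e)=-\epsilon^n/(q_n\cdot e)$. Given an open interval $J\subset\R\setminus\{0\}$ and $n_1\in\N$, the set of $e$ with $s_n(e)\in J$ for some $n\ge n_1$ is open. It is also dense, since it contains points within $o(1)$ of the two directions orthogonal to $q_n$. By Baire's theorem there is $e$ such that every real $s\ne0$ is a limit point of the sequence $s_n(e)$. Along a corresponding subsequence,
\[
|q_n|^2\,|q_n\cdot(x_0+se)+p_n|\asymp|1-s/s_n(e)|\to0 .
\]
So $x_0$ is the only badly approximable point on the line $x_0+\R e$.
\end{proof}

\end{document}
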